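\documentclass[reqno]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\PP{{\mathbb P}^1}
\newcommand\QED{$\quad\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Arithmetic of Multipliers for Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this note is the ring generated by the multipliers of a
rational map of degree $n\ge2$. Following Milnor \cite{M1}, we write
$\overline A$ for the ring of complex numbers which are integral over a subring
$A\subset\C$. Extending work of Bousch \cite{Bo}, he proved that a finite
periodic point $w$ of $g_b(w)=(w^n+b)/n$ and its multiplier $\mu$ satisfy
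$$\overline{\Z[\mu]}=\overline{\Z[w]}=\overline{\Z[b]}=\overline{\Z[b^{n-1}]}.$$
So the multipliers of $g_b$ lie in $\overline A$ exactly when $b$ does. He
asked which rational maps in general have only algebraic integers as
multipliers. We will give a criterion which applies to every rational map, and
will extend the description by a single orbit to all maps with two critical
points.

By a \textbf{\textit{place}} of $A$ we mean a nontrivial non-archimedean
absolute value on $\C$ which is at most $1$ on $A$. Any non-archimedean
absolute value defines a chordal metric on the projective line, and a chordal
derivative:
$$[x,y]=\frac{|x-y|}{\|x\|\,\|y\|},\qquad
F^\#(x)=|F'(x)|\,\frac{\|x\|^2}{\|F(x)\|^2},\qquad
\text{where }\ \|x\|=\max(1,|x|).$$
Both extend to infinity and to poles by continuity. An orbit is
\textbf{\textit{repelling}} if its multiplier has $|\mu|>1$. We write $f^k$ for
the $k$-th iterate. When $f=P/Q$, the letter $\rho$ denotes the nonzero
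resultant of $P$ and $Q$, regarded as forms of degree $n$.

The results are stated in \S\ref{s1} and proved in \S\ref{s2}. An example in
\S\ref{s3} shows that, in general, orbits of bounded period do not suffice.

\section{Integral Multipliers.}\label{s1}

Here is the main result. A map can be written in the form it requires
whenever its coefficients are algebraic over $A$.

\begin{theorem}\label{t-main}
Let $A\subset\C$ be a finitely generated ring, and let $f=P/Q$ have degree
$n\ge2$, where $P$ and $Q$ have coefficients in $\overline A$. The following
are equivalent.
\begin{itemize}
\item[(a)] Every multiplier of $f$ belongs to $\overline A$.
\item[(b)] There is a constant $\Delta\ne0$ such that, for every $k\ge1$, the
rational function $\Delta\cdot(f^k)'$ is integral over the ring $A[f^k]$.
\item[(c)] Condition {\rm(b)} holds with $\Delta=\rho^{1800n^2}$.
\item[(d)] At every place of $A$, the iterates of $f$ are equicontinuous at
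each point of $\PP(\C)$.
\end{itemize}
\end{theorem}

In other words, the multipliers are integral precisely when the derivatives of
all the iterates have a common denominator. For $g_b$ with $b\in\overline A$ one
can take $\Delta=1$. The case $A=\Z$ gives an answer to Milnor's question.

\begin{coro}\label{c-Z}
All multipliers of a complex rational map of degree $n\ge 2$ are algebraic
integers if and only if it is a flexible Latt\`es map, or is conjugate to some
$f\in\overline\Q(z)$ for which there is an integer $\Delta>0$ making
$\Delta\cdot(f^k)'$ integral over $\Z[f^k]$ for all $k$.
\end{coro}

For a map with just two critical points we can say much more. After a
conjugation it has the form
\begin{equation}\label{e-bi}
f(z)=\frac{az^n+b}{cz^n+d}\qquad\text{with}\qquad ad-bc=n .
\end{equation}
Put $X=bc$ and $Y=a^{n+1}b^{n-1}+c^{n-1}d^{n+1}$. Apart from factors of $n$ and
$n^n$, these are the conjugacy invariants introduced in \cite{M2}.

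\begin{theorem}\label{t-bi}
Let $f$ be the map \eqref{e-bi}.
\begin{itemize}
\item[(a)] If $\mu$ is the multiplier of any one orbit of period at least two,
then $\overline{\Z[X,\mu]}=\overline{\Z[X,Y]}$. If $\mu$ and $\mu'$ belong to
two distinct fixed points, then
$\overline{\Z[X,\mu,\mu']}=\overline{\Z[X,Y]}$.
\item[(b)] Every multiplier of $f$ is integral over the ring $A_1$ generated by
the fixed point multipliers. If $n$ is not a prime power, then
$\overline{A_1}=\overline{\Z[X,Y]}$.
\end{itemize}
\end{theorem}

For $g_b$ we have $X=0$ and $Y=b^{n-1}$, and the fixed point at infinity has
$\mu'=0$. Thus Milnor's equality $\overline{\Z[\mu]}=\overline{\Z[b^{n-1}]}$ is
the polynomial case of part (a). When $n=2$, the first assertion of (b) follows
from Silverman \cite{S1}. Integrality theorems for some other one-parameter
polynomial families are proved in \cite{MST}.

Theorem \ref{t-main} rests on a statement about one absolute value at a time.
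Let $K$ be an algebraically closed field of any characteristic, complete for a
nontrivial non-archimedean absolute value.

\begin{theorem}\label{t-loc}
Let $f=P/Q\in K(z)$ have degree $n\ge2$, where the coefficients of $P$ and $Q$
have absolute value at most $1$. Let $L_k$ be the least chordal Lipschitz
constant of $f^k$ on $\PP(K)$. Then
\begin{equation}\label{e-rate}
\lim_{k\to\infty}L_k^{1/k}=\sup\ \max\big(1,|\mu|^{1/h}\big),
\end{equation}
the supremum being over all periodic orbits in $\PP(K)$, with $h$ the period and
$\mu$ the multiplier. If none of these orbits is repelling, then
$$(f^k)^\#\le|\rho|^{-1800n^2}\qquad\text{and}\qquad
L_k\le|\rho|^{-3600n^2-4}\qquad\text{for all }k .$$
\end{theorem}

The (classical) Julia set consists of the points of $\PP(K)$ near which the
iterates are not equicontinuous. It contains every repelling orbit. B\'ezivin
\cite{Be} proved that a rational map over $\C_p$ which has one repelling orbit
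has repelling periodic points dense in its Julia set. Hence we obtain a proof of
the repelling density conjecture of Hsia \cite{Hs} over $\C_p$.

\begin{coro}\label{c-hsia}
The Julia set of $f$ is nonempty if and only if $f$ has a repelling orbit. For
every $f\in\C_p(z)$ of degree at least two, the Julia set is the closure of the
set of repelling periodic points.
\end{coro}

The conjecture was known for $p>n$ by Favre and Rivera-Letelier \cite{FR}, and
for $n\le3$ (see Truong \cite{T} and the references there). Most recently Fan,
Nie and Wang \cite{FNW} proved it for maps with coefficients in
$\overline\Q_p$, and more generally when the Julia set contains a nonempty
compact forward invariant set. Their theorem gives the equivalence of (a) and
(d) in Theorem \ref{t-main} when $A=\Z$. A uniform bound on the $(f^k)^\#$ was
found for cubic maps in \cite{T}. Theorem \ref{t-loc} has no restriction on the
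degree, the coefficients or the field, and its bound depends only on $n$ and
$|\rho|$. This uniformity is what produces the common denominator $\Delta$.

\begin{rem}
Density can fail in characteristic $p$. The map $f(z)=\lambda z+z^{p+1}$
satisfies $f'(z)=f(z)/z$, so all finite orbits except $\{0\}$ have multiplier
$1$. If $|\lambda|>1$, then $0$ is the only repelling periodic point, although
all its preimages lie in the Julia set.
\end{rem}

\section{Proofs.}\label{s2}

We begin over the field $K$, with $f$ as in Theorem \ref{t-loc}. The chordal
metric is a complete ultrametric of diameter $1$. Write
$D(z,r)=\{x:[x,z]<r\}$. The M\"obius maps with integral coefficients and unit
determinant are isometries and act transitively, so we can move any source or
target point to $0$. Put
$$M(F)=\sup F^\#,\qquad M_k=M(f^k),\qquad \Lambda=|\rho|^{-2}\ge1 .$$
The chain rule gives $M_{j+k}\le M_jM_k$, so the limit
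$B=\lim M_k^{1/k}=\inf M_k^{1/k}$ exists. It is standard that
$$|\rho|\,\|x\|^n\le\max(|P(x)|,|Q(x)|)\le\|x\|^n$$
and that $f$ is $\Lambda$-Lipschitz. (See \cite[Theorem 2.14]{S2} and its
proof.)

A nonzero polynomial $S$ of degree at most $m$ can be factored to give
\begin{equation}\label{e-fac}
|S(x)|/\|x\|^m=\kappa\,[x,a_1]\cdots[x,a_m]\le\kappa .
\end{equation}
Here $\kappa$ is constant, and the $a_i$ are the zeros of $S$ together with
$m-\deg S$ copies of $\infty$. If $f'\ne0$, apply this to $S=P'Q-PQ'$ with
$m=2n-2$. The zeros are the critical points $\omega_i$, and
$\kappa\prod[x,\omega_i]\le f^\#(x)\le\Lambda\kappa$. Therefore
\begin{equation}\label{e-crit}
f^\#(x)\ge\Lambda^{-1}M_1\,[x,\omega_1]\cdots[x,\omega_{2n-2}] .
\end{equation}

Four lemmas will be needed. The first is routine.

\begin{lem}\label{l-disk}
Let $F$ be an $L$-Lipschitz rational map with $L\ge1$, and let $m=F^\#(z)$.
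\begin{itemize}
\item[(i)] If $\delta=[x,z]<1/L$, then
$[F(x),F(z)]\le\max(m\delta,L^2\delta^2)$ and $F^\#(x)\le\max(m,L^2\delta)$.
\item[(ii)] If $0<r\le m/L^2$, then $F$ maps $D(z,r)$ onto $D(F(z),mr)$,
multiplying all distances by $m$. In particular $F^\#=m$ on $D(z,r)$.
\end{itemize}
\end{lem}

{\bf Proof.} Take $z=F(z)=0$. Since $F$ maps $D(0,1/L)$ into $D(0,1)$, it is
given there by a series $\sum_{i\ge1}a_ix^i$ with $|a_1|=m\le L$ and
$|a_i|\le L^i$. Thus, for $|x|,|x'|\le s<1/L$,
$$|F(x)-F(x')-a_1(x-x')|\le L^2s\,|x-x'| .$$
This gives everything except surjectivity. If $|y|<mr$, then
$x\mapsto x+(y-F(x))/a_1$ is a contraction of the disk $|x|\le|y|/m$, and its
fixed point solves $F(x)=y$.\QED

The next lemma is a quantitative form of one in \cite{T}, which says that bounded
derivatives imply equicontinuity. Truong relates his approach to an idea of
T.~Silverman.

\begin{lem}\label{l-lip}
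Let $C,\lambda\ge1$. If $M_j\le C\lambda^j$ for $0\le j\le k$, then
$L_k\le(C\Lambda)^2\lambda^k$.
\end{lem}

{\bf Proof.} We need only consider points $x,z$ at distance
$\delta<(C\Lambda)^{-2}\lambda^{-k}$. Put $z_j=f^j(z)$ and
$\delta_j=[f^j(x),z_j]$, and let
$$m_j=\max_{0\le i\le j}\lambda^i\,(f^{j-i})^\#(z_i)\le C\lambda^j .$$
Then $m_0=1$ and $m_{j+1}=\max(f^\#(z_j)m_j,\lambda^{j+1})$. Suppose that
$\delta_j\le m_j\delta$ for some $j<k$. It follows that $\delta_j<1/\Lambda$ and
$\Lambda^2\delta_j^2\le\lambda^j\delta$, so Lemma \ref{l-disk}(i) gives
$\delta_{j+1}\le m_{j+1}\delta$. By induction,
$\delta_k\le C\lambda^k\delta$.\QED

The complex analogue of the following is due to Przytycki (see
\cite[Theorem P]{BE}). The proof selects good times along an orbit in the manner
of Pliss \cite{P}.

\begin{lem}\label{l-close}
If $B>1$, then $B=\sup|\mu|^{1/h}$. In particular, $f$ has a repelling orbit.
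\end{lem}

{\bf Proof.} Every orbit satisfies $|\mu|\le M_{jh}^{1/j}$ for all $j$, so
$|\mu|^{1/h}\le B$. For the converse, fix $\lambda$ with $\sqrt B<\lambda<B$.
Choose $C\ge1$ so that $M_j\le C\lambda^{2j}$ for all $j$, and put
$\eta=1/(C\Lambda^2)$.

Given an orbit $z_0\mapsto z_1\mapsto\cdots$, call $\tau$ a
\textbf{\textit{record time}} if the numbers $u_j=(f^{\tau-j})^\#(z_j)$ satisfy
$u_j\ge\lambda^{\tau-j}$ for $0\le j\le\tau$. In that case, for $j<\tau$,
$$u_j\,f^\#(z_j)=u_j^2/u_{j+1}\ge\lambda^{2(\tau-j)}/M_{\tau-j-1}\ge1/C .$$
So $\eta/u_j\le f^\#(z_j)/\Lambda^2$, and Lemma \ref{l-disk}(ii) applies at each
step. It shows that $f^{\tau-j}$ maps $D(z_j,\eta/u_j)$ onto $D(z_\tau,\eta)$,
multiplying distances by $u_j$. If also $[z_j,z_\tau]<\eta$, the inverse of this
map is a contraction of $D(z_\tau,\eta)$. Its fixed point is periodic, with
$|\mu|^{1/h}\ge\lambda$. It therefore suffices to find an orbit with two record
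times at which its points are less than $\eta$ apart.

Since $K$ is not locally compact, we need the following observation. {\it If
$F^\#(z)>1/\eta$, then $D(z,\eta)$ contains a zero or pole of $F$.} To see this,
take $z=0$, and arrange that $|F(0)|\le1$ by passing to $1/F$ if necessary. If
all zeros and poles $a$ had $|a|\ge\eta$, then
$F^\#(0)\le|F'(0)/F(0)|=|\sum\pm1/a|\le1/\eta$.

For large $N$, choose $z_0$ with $(f^N)^\#(z_0)\ge B^N/2$. The numbers
$s_j=\lambda^{-j}(f^j)^\#(z_0)$ satisfy
$$s_0=1,\qquad s_{j+1}\le\Lambda s_j,\qquad s_N\ge(B/\lambda)^N/2 .$$
Let $T=2\Lambda/\eta$, and let $I$ be the largest integer with $T^I\le s_N$.
There is an integer $g$, independent of $N$, such that $I\ge2N/g$ for all large
$N$. For $0\le i\le I$, let $\tau_i$ be the first $j$ with $s_j\ge T^i$. Then
$s_{\tau_i}\le\Lambda T^i$, so $0=\tau_0<\cdots<\tau_I\le N$. Each $\tau_i$ is a
record time, and
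$$(f^{\tau_{i+1}-\tau_i})^\#(z_{\tau_i})\ge T/\Lambda>1/\eta .$$
At least $I/2$ of the gaps $\tau_{i+1}-\tau_i$ are at most $g$. For each of
these, $z_{\tau_i}$ is at distance less than $\eta$ from a zero or pole of one
of the maps $f,\dots,f^g$. These zeros and poles form a finite set which does
not depend on $N$. So for large $N$ two of the points $z_{\tau_i}$ lie in one
disk of radius $\eta$, as required.\QED

The last lemma is the key to the argument. We first attach an equation to any
rational map $F$ of degree $\ell$ with $F'\ne0$. Setting $y=F(x)$, let
\begin{equation}\label{e-char}
t^\ell+\sigma_1(y)\,t^{\ell-1}+\cdots+\sigma_\ell(y)
\end{equation}
be the characteristic polynomial of $F'(x)$ for the field extension
$K(x)/K(y)$. For all $y\in K$ outside a finite exceptional set, its roots are
the values of $F'$ at the $\ell$ points of $F^{-1}(y)$. Let $\Phi(y)$ be the
largest value of $F^\#$ on $F^{-1}(y)$. The roots have absolute value at most
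$\Phi(y)\|y\|^2$, so that
\begin{equation}\label{e-sig}
|\sigma_j(y)|\le\Phi(y)^j\,\|y\|^{2j}
\end{equation}
outside the exceptional set. As $\Phi$ is bounded, {\it each $\sigma_j$ is a
polynomial of degree at most $2j$, whatever the degree of $F$.}

\begin{lem}\label{l-key}
Let $0<r\le\epsilon\le1$, and suppose that the disks
$D(w_1,\epsilon),\dots,D(w_N,\epsilon)$ are disjoint. Then every rational map
$F$ with $F'\ne0$ satisfies
$$\sup\Big\{F^\#(x)\ :\ F(x)\in\bigcup_iD(w_i,r)\Big\}
\ \ge\ \epsilon^2\,r^{2/N}M(F).$$
\end{lem}

(Compare \cite[\S2]{FNW}, where a preimage with large derivative is found from a
product formula on one disk, under a hypothesis on the critical values. Using
all the $\sigma_j$ lets us do without any such hypothesis.)\medskip

{\bf Proof.} It is enough to prove the inequality with $M(F)$ replaced by an
arbitrary value $m=F^\#(x_0)>0$. After an isometry of the source, $|x_0|\le1$.
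Since $F^\#$ is constant near $x_0$, we may also assume that $y_0=F(x_0)$ is
finite and not exceptional. Then \eqref{e-char} has at $y_0$ a root of absolute
value $m\|y_0\|^2$. Hence $|\sigma_j(y_0)|\ge m^j\|y_0\|^{2j}$ for some $j$.
Factor this $\sigma_j$ as in \eqref{e-fac}, with $2j$ zeros. The constant
$\kappa$ is at least $m^j$, so \eqref{e-sig} yields
$$\Phi(y)\ge m\,\big([y,a_1]\cdots[y,a_{2j}]\big)^{1/j}$$
for all nonexceptional $y$. One of our disks, say $D(w,\epsilon)$, contains at
most $2j/N$ of the $a_i$. Let $s<r$ belong to $|K^*|$. The residue field is
infinite, so there is a nonexceptional $y$ with $[y,w]\le s$ and $[y,a_i]\ge s$
for all $i$. The $a_i$ outside $D(w,\epsilon)$ have $[y,a_i]\ge\epsilon$. Thus
$\Phi(y)\ge m\,\epsilon^2s^{2/N}$. Now let $s$ tend to $r$.\QED

{\bf Proof of Theorem \ref{t-loc}.} Since $f$ is surjective,
$L_k\ge\max(1,M_k)$. Together with Lemma \ref{l-lip}, this shows that
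$\lim L_k^{1/k}=\max(1,B)$. Equation \eqref{e-rate} follows from Lemma
\ref{l-close} and the inequality $|\mu|^{1/h}\le B$.

Now assume that there is no repelling orbit, and put $\nu=900n^2$. We will show
that $M_k\le\Lambda^\nu$ for all $k$. This is the first of the asserted bounds,
and by Lemma \ref{l-lip} it implies the second. Suppose instead that $k$ is the
least integer with $M_k>\Lambda^\nu$. Then $\Lambda\ge M_1>1$ and $k>\nu$, while
$M_j\le\Lambda^{\nu+1}$ for all $j\le k$. Choose an orbit
$z_0\mapsto z_1\mapsto\cdots$ with $(f^k)^\#(z_0)>\Lambda^\nu$. Put
$$q=6n,\qquad \eta=\Lambda^{-2q},\qquad \epsilon=\Lambda^{-72n^2}.$$
Let $V$ consist of the images of the critical points under $f$, $f^2$ and $f^3$.
This set has fewer than $q$ elements.\smallskip

{\it Step 1. One of $z_0,\dots,z_q$ has distance at least $\eta$ from $V$.}
Otherwise $[z_i,z_j]<\eta$ for some $i<j\le q$. Apply Lemma \ref{l-disk} to
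$F=f^{j-i}$ at $z_i$, with $L=\Lambda^q$, so that $\eta=L^{-2}$. Write
$D=D(z_i,\eta)=D(z_j,\eta)$. If $F^\#(z_i)>1$, then by (ii) an inverse branch of
$F$ contracts $D$ into itself, and we obtain a repelling orbit. So
$F^\#(z_i)\le1$. Then (i) shows that $F(D)\subset D$, with $F^\#\le1$ on $D$.
Writing $k=i+e(j-i)+e'$ with $0\le e'<j-i$, we find
$(f^k)^\#(z_0)\le\Lambda^{i+e'}\le\Lambda^q$, a contradiction.\smallskip

Let $z=z_i$ be a point given by Step 1, and let $G=f^{k-i}$. Then
$G^\#(z)>\Lambda^{\nu-q}$, and $G$ is $\Lambda^{2\nu+4}$-Lipschitz by Lemma
\ref{l-lip}. Hence, by Lemma \ref{l-disk}(ii),
\begin{equation}\label{e-G}
G^\#>\Lambda^{\nu-q}\qquad\text{throughout }\ D(z,\Lambda^{-3\nu-q-8}).
\end{equation}

{\it Step 2. Pulling back by $f^3$.} If $f^3(w)=z$, then $w$, $f(w)$ and
$f^2(w)$ have distance at least $\eta\Lambda^{-3}$ from every critical point. By
\eqref{e-crit}, the value of $f^\#$ at each of these three points is at least
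$$\Lambda^{-1-(2n-2)(12n+3)}\ge\Lambda^{2-24n^2}.$$
So $(f^3)^\#(w)\ge\Lambda^6\epsilon$. By Lemma \ref{l-disk}(ii), the map $f^3$
is injective on $D(w,\epsilon)$, with $(f^3)^\#\ge\epsilon$ there. It follows
that $z$ has $n^3\ge8$ distinct preimages $w$, and that their disks
$D(w,\epsilon)$ are disjoint. Put $r=\Lambda^{-3\nu-q-11}\le\epsilon$. Since
$f^3$ carries $D(w,r)$ into the disk of \eqref{e-G}, we have
$$(G\circ f^3)^\#\ge\Lambda^{\nu-q}\epsilon\qquad\text{on each }D(w,r).$$

{\it Step 3. Exponential growth.} Apply Lemma \ref{l-key} to eight of these
disks and to $F=f^j$, where $j\ge0$ is arbitrary. Since
$G\circ f^3\circ F=f^{j+k-i+3}$, the chain rule gives
$$M_{j+k-i+3}\ \ge\ \Lambda^{\nu-q}\,\epsilon^3\,r^{1/4}M_j
\ =\ \Lambda^{(36n^2-30n-11)/4}\,M_j .$$
The last exponent is positive for $n\ge2$. Therefore $B>1$, and Lemma
\ref{l-close} provides a repelling orbit. This contradiction completes the
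proof.\QED

We return to the complex numbers, using a standard criterion. {\it If $A$ is
finitely generated, then $\xi\in\overline A$ if and only if $|\xi|\le1$ at every
place of $A$.} Indeed, if $\xi\notin\overline A$, then $1/\xi$ lies in a maximal
ideal of the Noetherian domain $A[1/\xi]$. Such an ideal is the center of a
discrete valuation \cite[\S6.3]{SH}, and the associated absolute value extends
to $\C$. The converse is immediate. Whenever a place has been chosen, $K$ will
be the corresponding completion of $\C$. It is algebraically closed, and passing
to $K$ introduces no new periodic points.\medskip

{\bf Proof of Theorem \ref{t-main}.} By the criterion, (a) says that there is no
repelling orbit at any place of $A$. By Theorem \ref{t-loc}, this is equivalent
to (d). Clearly (c) implies (b). For the remaining implications, let $F=f^k$ and
form the polynomials $\sigma_j\in\C[y]$ of \eqref{e-char}. At a given place,
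consider the condition
\begin{equation}\label{e-unit}
|\Delta F'(x)|\le1\qquad\text{for all $x\in K$ with }|F(x)|\le1 .
\end{equation}
It implies that $|\Delta^j\sigma_j(y)|\le1$ at all but finitely many points of
the closed unit disk. Hence it implies that all coefficients of
$\Delta^j\sigma_j$ have absolute value at most $1$.

If (a) holds, Theorem \ref{t-loc} gives \eqref{e-unit} at every place of $A$,
with $\Delta=\rho^{1800n^2}$. So each $\Delta^j\sigma_j$ lies in
$\overline A[y]$. The equation \eqref{e-char} then shows that $\Delta F'$ is
integral over $\overline A[F]$, and hence over $A[F]$. This proves (c).

If (b) holds, then \eqref{e-unit} holds at every place of $A$. Fix one. The
bound on the coefficients of $\Delta^j\sigma_j$, with $\deg\sigma_j\le2j$, gives
\begin{equation}\label{e-grow}
|\Delta\,(f^k)'(x)|\le\|f^k(x)\|^2
\end{equation}
for all $k$, whenever $x$ and $f^k(x)$ are finite. At a finite periodic point,
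the powers of the multiplier are therefore bounded, so that $|\mu|\le1$.

It remains to exclude a repelling fixed point at infinity. If there is one, then
$f$ is not a polynomial, so it has a finite pole $u$, of some order $e$. By
Lemma \ref{l-disk}(ii), a finite point $y_0$ close to infinity has preimages
$y_i\to\infty$ with
$$f^i(y_i)=y_0,\qquad |y_i|=|\mu|^i|y_0|,\qquad |(f^i)'(y_i)|=|y_0|/|y_i| .$$
Choose $x_i\to u$ with $f(x_i)=y_i$. Since $e\ne0$ in $K$, we have
$|f'(x_i)|=|e|\,|y_i|/|x_i-u|$ for large $i$. Thus
$|(f^{i+1})'(x_i)|=|ey_0|/|x_i-u|$ is unbounded, although $f^{i+1}(x_i)=y_0$.
This contradicts \eqref{e-grow}, and proves (a).\QED

{\bf Proof of Corollary \ref{c-Z}.} Flexible Latt\`es maps have integer
multipliers. If all multipliers of a map are algebraic, their symmetric
functions are constant on the smallest subvariety, defined over $\overline\Q$,
of the space of rational maps which contains it. By McMullen's theorem
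\cite{Mc}, an irreducible algebraic family with constant multipliers consists
either of flexible Latt\`es maps or of mutually conjugate maps. In the second
case our map is conjugate to one over $\overline\Q$. Now apply Theorem
\ref{t-main} with $A=\Z$, noting that the algebraic integer $\rho$ divides a
positive integer.\QED

{\bf Proof of Theorem \ref{t-bi}.} Put $Y_1=a^{n+1}b^{n-1}$ and
$Y_2=c^{n-1}d^{n+1}$, so that $Y_1Y_2=X^{n-1}(X+n)^{n+1}$. Conjugating by
$z\mapsto s^2z$ replaces $(a,b,c,d)$ by
$(as^{n-1},bs^{-n-1},cs^{n+1},ds^{1-n})$, and conjugating by $z\mapsto1/z$
replaces it by $(d,c,b,a)$. Writing $w=f(z)$, a direct computation gives
\begin{equation}\label{e-der}
f'(z)=\frac{n^2z^{n-1}}{(cz^n+d)^2}=\frac{(dw-b)(a-cw)}{z}.
\end{equation}
Fix a place of $\Z$. We consider three cases.\smallskip

{\it Case 1. If $|X|\le1$ and $|Y|\le1$, then no orbit is repelling.} Here $bc$,
$ad$, $Y_1$ and $Y_2$ all have absolute value at most $1$. These four
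inequalities say exactly that
$$\max\big(|b|^{1/(n+1)},|d|^{1/(n-1)}\big)\le
\min\big(|a|^{-1/(n-1)},|c|^{-1/(n+1)}\big).$$
Choosing $|s|$ between the two sides, we may assume that
$|a|,|b|,|c|,|d|\le1$. Since $a(cz^n+d)-c(az^n+b)=n$, we get, for $|z|\le1$,
$$f^\#(z)=\frac{|n|^2|z|^{n-1}}{\max(|az^n+b|,|cz^n+d|)^2}\le1 .$$
By symmetry the bound also holds for $|z|\ge1$.\smallskip

{\it Case 2. If $|X|\le1<|Y|$, then one fixed point is attracting and all other
orbits are repelling.} We may assume that $|Y_1|>1$ and, after scaling, that
$|a|=|b|=H>1$. Then $|c|,|d|\le1/H$, so $|f(z)|\ge H^2$ whenever $|z|\ne1$. In
the coordinate $1/z$, the map therefore strictly contracts the disk $|z|>1$ into
itself. That disk contains a single periodic point, which is fixed and
attracting. All other periodic points lie on $|z|=1$, and \eqref{e-der} gives
$|f'(z)|=H^2$ at each of them. Note that some fixed point is repelling, since
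the attracting one is simple.\smallskip

{\it Case 3. If $|X|>1$ and no fixed point is repelling, then $n$ is a prime
power and no orbit is repelling.} Here $|ad|=|bc|=|X|$. Scale so that $a=c$, and
put $R=|X|^{-1/2}<1$. Then $|cd|=R^{-2}$, and $1-b/d=n/(cd)$ has absolute value
at most $R^2$. Neither $0$ nor $\infty$ is fixed. By \eqref{e-der}, a fixed
point with $|w-1|>R$ would have
$$|f'(w)|=\frac{|w-1|^2}{R^2|w|}>1 .$$
So all fixed points satisfy $|w-1|\le R$. Choose $r$ with $|r|=R$, and
substitute $z=1+ru$. The map becomes $u\mapsto e/S(u)$, where
$$S(u)=\frac{(1+ru)^n+d/c}{r^n},\qquad e=\frac{-n}{c^2r^{n+1}} .$$
The monic polynomial $uS(u)-e$ has all its roots in the closed unit disk. Hence
$e$ and the coefficients of $S$ have absolute value at most $1$. In particular
$|\binom nj|<1$ for $0<j<n$, which forces $n$ to be a power of the residue
characteristic. Also $|1+d/c|<1$, so $|c|^2=|cd|=R^{-2}$ and $|e|=|n|R^{1-n}$.
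This is exactly the value of $|S'(u)|$ for $|u|\le1$. The chordal derivative of
$e/S$ is
$$|e\,S'(u)|\,\|u\|^2\big/\max(|e|,|S(u)|)^2 .$$
It is at most $1$ for $|u|\le1$, and at most $|u|^{1-n}$ for $|u|>1$. So no
orbit is repelling.\smallskip

Cases 1 and 2 show that the rings compared in (a) have the same places, and
hence the same integral closure. At a place of $A_1$ we must be in Case 1 or
Case 3, so every multiplier lies in $\overline{A_1}$. If $n$ is not a prime
power, only Case 1 can occur, so $X,Y\in\overline{A_1}$. Finally, Case 1 shows
that $A_1\subset\overline{\Z[X,Y]}$.\QED

\section{Orbits of High Period.}\label{s3}

Huguin \cite{Hu} proved that the multipliers of periods one and two define a
finite morphism, over $\Q$, on the moduli space of polynomials of degree $n$.
Thus all multipliers of a polynomial are integral over the $\Q$-algebra
generated by these. One might hope for a similar result over $\Z$, which would
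replace the infinitely many conditions of Theorem \ref{t-main} by a test on
orbits of small period. No such test exists in degree five.

\begin{theorem}\label{t-ex}
Let $f(z)=z^2(z-t)^3$. All multipliers of $f$ are algebraic integers if and only
if $27t^8$ is an algebraic integer. If
$$t=3^{-\alpha}\qquad\text{with}\qquad \alpha=3/(8-2^{3-N}),\quad N\ge1,$$
then all multipliers of period at most $N$ are algebraic integers, but some
multiplier of period $N+1$ is not.
\end{theorem}

{\bf Proof.} Fix a place of $\Z$. If $|t|\le1$, then $f$ is $1$-Lipschitz and
has no repelling orbit. Suppose that $T=|t|>1$. All finite periodic points lie
in the disk $E=\{|z|\le T\}$. Its preimage consists of the two disks
$$E_0=\{|z|\le T^{-1}\},\qquad E_1=\{|z-t|\le T^{-1/3}\},$$
each of which maps onto $E$. The multiplier of a finite orbit other than $\{0\}$
is the product, along the orbit, of
$$\theta(z)=zf'(z)/f(z)=2+3z/(z-t).$$
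On $E_0$ we have $|\theta|\le1$, with equality if $|2|=1$. We also have
$T^3|f(z)|=(T^3|z|)^2$ there. So if a point $z\in E_1$ first returns to $E_1$
after $i$ steps, then $(T^3|f(z)|)^{2^{i-1}}=T^4$. Since $|f(z)|=T^2|z-t|^3$,
this yields
\begin{equation}\label{e-ex}
\big|3z/(z-t)\big|^3=|27|\;T^{\,8-2^{3-i}} .
\end{equation}
Thus an orbit can be repelling only if \eqref{e-ex} exceeds $1$ for one of its
return times $i$.

Conversely, for each $i$ there is an orbit of period $i$ which meets $E_1$ just
once. Indeed, pulling $E$ back $i-1$ times through $E_0$ and then once through
$E_1$ gives a disk $E'\subset E_1$ with $f^i(E')=E$. As $E'$ has smaller radius
than $E$, the polynomial $f^i(z)-z$ also maps $E'$ onto $E$, so it has a zero in
$E'$. If $|3|=1$, the orbit with $i=1$ is repelling. If $|3|<1$, then $|2|=1$,
and the orbit is repelling whenever \eqref{e-ex} exceeds $1$.

In all cases, then, a repelling orbit exists if and only if $|27t^8|>1$. This
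proves the first assertion. For $t=3^{-\alpha}$ only the places with $|3|<1$
matter, and at these \eqref{e-ex} exceeds $1$ precisely when $i>N$.\QED

\begin{rem}[Two Questions]
The exponent $1800n^2$ was chosen for convenience, and we have not tried to
minimize it.
\begin{quote}
{\it Can it be replaced by a constant independent of $n$?}
\end{quote}
In the presence of a repelling orbit, Equation \eqref{e-rate} gives only the
exponential rate of growth of the $L_k$.
\begin{quote}
{\it Is the ratio $L_k/B^k$ bounded whenever $B>1$?}
\end{quote}
\end{rem}

\bigskip
\end{document}
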